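\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Generic fractional flows become mean convex]{Generic solutions of the fractional mean curvature flow become mean convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fractional mean curvature flow of a generic compact set becomes strictly mean convex before it disappears, in every dimension and for every order $s\in(0,1)$. In particular, only star-shaped self-shrinkers can describe the extinction of a generic solution. The proof uses no monotonicity formula and no regularity of the flow.
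\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and $s\in(0,1)$. A family of sets $E_t\subset\R^n$ with outer normal $\nu$ moves by fractional mean curvature if
\begin{equation}\label{flow}
\partial_t x\cdot\nu=-H_s(x,E_t),\qquad H_s(x,E):={\rm p.v.}\int_{\R^n}\frac{1-2\chi_E(y)}{|x-y|^{n+s}}\,dy .
\end{equation}
This is the gradient flow of the fractional perimeter of \cite{CRS}. Smooth solutions exist for a short time \cite{JL}, and they can pinch even in the plane \cite{CSV}. The level set method \cite{Im,CMP} continues the evolution past singularities. It assigns to each compact set $E$ compact sets $E_t$, which are nonempty up to a finite extinction time $T$.

The simplest models for a singularity are the self-shrinkers, that is, the sets $\Sigma$ such that $|t|^{1/(1+s)}\Sigma$ solves \eqref{flow} for $t<0$. They are characterized by
\begin{equation}\label{shr}
x\cdot\nu=(1+s)H_s(x,\Sigma)\qquad\text{on }\partial\Sigma .
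\end{equation}
The classical mean curvature flow has many self-shrinkers, but Colding and Minicozzi \cite{CM} showed that spheres and cylinders are the only stable nonflat ones. For a generic closed surface in $\R^3$ no other singularity occurs \cite{CCMS,CCS,BK}, and the flow is mean convex near these \cite{CHH,BL}. This theory rests on Huisken's monotonicity formula \cite{Hu}, which has no known counterpart for \eqref{flow}.

In the fractional case, stability has been studied for particular self-shrinkers. Cesaroni and Novaga \cite{CN1} constructed self-shrinkers bounded by any number of concentric spheres, and proved that those different from the ball are unstable. They also pointed out that nothing like \cite{CM} was available. In \cite{CN3} they showed that the ball is stable above an explicit value of $s$ and unstable below it, and that nonround convex self-shrinkers bifurcate from it. So roundness cannot be expected in general, and one may ask which property of generic classical flows survives.

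\smallskip

We show that mean convexity does. We call the flow of a compact set \emph{eventually mean convex} if there are $t_*<T$ and $\kappa>0$ such that
\begin{equation}\label{emc}
E_{t+h}+B_{\kappa h}\subset E_t\qquad\text{for all }t\ge t_*,\ h>0 .
\end{equation}
This is the weak form of the inequality $H_s\ge\kappa$. Mean convexity is known to be preserved by the flow \cite{SV,CN2}. Our main result says that the flow also creates it: \emph{for every $u_0\in C^2_c(\R^n)$, and for all $\lambda$ in an open subset of full measure of $(0,\max u_0)$, the flow of $\{u_0\ge\lambda\}$ is eventually mean convex} (see Theorem \ref{main}). Hence \eqref{emc} holds for an open and dense family of smooth initial sets (see Corollary \ref{dense}). Nothing is assumed about the topology of the set, about earlier singularities, or about the rate and the shape of the final one.

We also prove an asymptotic form of \eqref{emc} whenever an isolated piece of a generic flow disappears (see Theorem \ref{pieces}). It follows that a self-shrinker which is not strictly star-shaped is never a blow-up of a generic flow at its extinction time. If it is compact, it is not the tangent flow at any earlier time either (see Corollary \ref{shrinkers}). This covers all the examples of \cite{CN1}, and it requires no symmetry.

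\smallskip

The proof follows the distance between $E_t$ and the complement of $E_{t-h}$. In Section \ref{sec:dist} we bound the distance between two disjoint flows from below by the volume between them. In Section \ref{sec:stab} we deduce that a flow which is monotone with a small time step soon becomes monotone with every time step. Section \ref{sec:gen} produces this coarse monotonicity from the fact that the extinction time is monotone in $\lambda$, hence differentiable almost everywhere.

Some of the ideas have precedents. The use of a family of nested flows comes from \cite{CCMS}, and the use of a monotone function of the parameter recalls Struwe's trick \cite{St}. Proposition \ref{harnack} uses a variable distance, as does Ilmanen's localized avoidance principle (see \cite{CCMS}), and it is a nonlinear parabolic relative of the weak Harnack inequality of \cite{CC}. Lemma \ref{density} is a parabolic version of the density estimates in \cite{CRS,KT}. The passage from coarse to exact monotonicity goes back to Caffarelli \cite{Caf}. For \eqref{flow} it was carried out by Cameron \cite{Cam}, with translations in space instead of time, to show that sets close to a Lipschitz subgraph become subgraphs.

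\section{Distance between two flows}\label{sec:dist}

The letters $c,C$ denote positive constants depending only on $n$ and $s$. We write $|\cdot|$ for the Lebesgue measure in space or in space-time, and we set
\[
K(z):=|z|^{-n-s},\qquad \mu(G):=\int_GK\,dz,\qquad Q_r(x,t):=B_r(x)\times(t-r^{1+s},t].
\]
Let $k$ be the curvature of the unit ball and $b:=\max\{1,((1+s)k)^{1/(1+s)}\}$. If a closed set $E$ misses an open ball $B$ of radius $r$ and $x\in E\cap\partial B$, then
\begin{equation}\label{ext}
H_s(x,E)=-kr^{-s}+2\int_{\R^n\setminus(E\cup B)}K(z-x)\,dz\in(-\infty,+\infty].
\end{equation}

We use the following facts from \cite{Im,CMP}. If $u_0$ is Lipschitz and constant outside a compact set, the level set equation for \eqref{flow} has a unique bounded continuous viscosity solution $u$ with datum $u_0$. The comparison principle holds, and $-u$ is also a solution. The set $\{u(\cdot,t)\ge\lambda\}$ depends only on $\{u_0\ge\lambda\}$, in a monotone way, and it is by definition the flow of this set. The characteristic function of $\{u\ge\lambda\}$ is a subsolution.

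Consequently the sets $\{u\ge\lambda\}$ and $\{u\le\lambda\}$ are \emph{subflows}. By this we mean closed sets $A\subset\R^n\times I$, where $I$ is a closed interval, whose slices $A_t$ satisfy:
\begin{itemize}
\item[(F1)] Let $(x,t)\in A$ with $t>\inf I$. Let $\varphi$ be smooth near $(x,t)$, with $\varphi(x,t)=0$, $\nabla\varphi(x,t)\ne0$, and $\varphi\ge0$ at the nearby points of $A$ with time at most $t$. Then $\partial_t\varphi+|\nabla\varphi|H_s(x,A_t)\le0$ at $(x,t)$.
\item[(F2)] Every point of $A_{t+\tau}$ lies within distance $b\tau^{1/(1+s)}$ of $A_t$.
\end{itemize}
Indeed, (F2) is the comparison with shrinking balls. Property (F1) follows from \cite[Definition 2]{Im} by letting the radius there tend to zero; as usual in parabolic problems, only past times matter. Subflows are invariant under translations and under the scaling $(x,t)\mapsto(rx,r^{1+s}t)$. They are always assumed to be defined at all the times involved in a statement.

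If $u_0\in C^2_c(\R^n)$, then for some $L>0$
\begin{equation}\label{lip}
|u(x,t)-u(x',t')|\le L\big(|x-x'|+|t-t'|\big).
\end{equation}
In fact, the level sets of $u_0$ have tangent balls of radius $|\nabla u_0|/\|\nabla^2u_0\|_\infty$ on both sides, so that $|\nabla u_0||H_s|$ is bounded. Hence $u_0\pm Lt$ are barriers, and \eqref{lip} follows by comparing $u$ with its translates.

\smallskip

Our first lemma takes the place of the classical inequality between the mean curvature and the norm of the second fundamental form.

\begin{lemma}\label{static}
Let $|\nu|=1$, $\Pi:=\{z\cdot\nu<0\}$ and $0<d<R$. Let $E,F$ be closed sets containing $0$, such that $F\cap B_d(e-d\nu)=\emptyset$ for all $e\in E\cap B_{2R}$. Then, with $G:=\R^n\setminus(E\cup F)$,
\[
\mu(E\triangle\Pi)\le kR^{-s}+\frac{2R}{sd}\,\mu(G).
\]
\end{lemma}

\begin{proof}
Let $B^\pm:=B_R(\pm R\nu)$ and $\vartheta:=1-d/R$. Since $E$ misses $B_d(d\nu)$ and $F$ misses $B_d(-d\nu)$, both $\mu(E\cap B^+)$ and $\mu(F\cap B^-)$ are finite. If $e\in E\cap B^+$, then $\vartheta e\in B^+$ and $|\vartheta e-(e-d\nu)|=\frac dR|e-R\nu|<d$, so $\vartheta e\notin F$. Therefore
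\[
\Big(1+\frac{sd}R\Big)\mu(E\cap B^+)\le\mu\big(\vartheta(E\cap B^+)\big)\le\mu(E\cap B^+)+\mu(G\cap B^+).
\]
In the same way $f\in F\cap B^-$ implies $\vartheta f\notin E$, whence $\frac{sd}R\mu(F\cap B^-)\le\mu(G\cap B^-)$. Finally, $E\triangle\Pi$ is covered by $E\cap B^+$, $F\cap B^-$, $G$ and $\R^n\setminus(B^+\cup B^-)$, and the last set has $\mu$-measure $kR^{-s}$.
\end{proof}

If in addition $|E\cap F|=0$, we have
\begin{equation}\label{sum}
H_s(0,E)+H_s(0,F)=2\mu(G),\qquad |H_s(0,E)|\le2\mu(E\triangle\Pi).
\end{equation}
The condition $|E\cap F|=0$ holds whenever each point of $E$ lies on the boundary of a ball missing $F$, since such a point is not a density point of $F$.

\begin{lemma}\label{contact}
Let $A,D$ be subflows, $\alpha\in(0,1]$, $O$ a bounded open set, and $w(x,t)>0$ a smooth function with $|\nabla w|\le1/2$. Suppose that the inequality
\[
\dist(a,D_{\alpha t})>w(a,t),\qquad a\in A_t\cap\overline O,
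\]
holds for $t=0$, always holds for $a\in\partial O$, and fails for the first time at $t=\bar t$. Then at time $\bar t$ it holds with $\ge$, and there are $x\in A_{\bar t}\cap O$ and a unit vector $\nu$ such that $y:=x+w(x,\bar t)\nu\in D_{\alpha\bar t}$ and
\begin{equation}\label{two}
|\nu+\nabla w(x,\bar t)|\,H_s(x,A_{\bar t})+\alpha H_s(y,D_{\alpha\bar t})\le\partial_tw(x,\bar t).
\end{equation}
In particular, both curvatures are finite.
\end{lemma}

\begin{proof}
The first assertion follows from (F2). Let $(a_j,t_j,z_j,t_j')$ minimize
\[
|a-z|-w(a,t)+j(t-t')^2\qquad\text{among }t,t'\in[0,\bar t],\ a\in A_t\cap\overline O,\ z\in D_{\alpha t'} .
\]
The minimum is at most zero. Hence, along a subsequence, $t_j,t_j'\to\bar t$, $a_j\to x\in O$ and $z_j\to y$, with $|x-y|=w(x,\bar t)$. We apply (F1) to $A$ at $(a_j,t_j)$ and to $D$ at $(z_j,\alpha t'_j)$. In the sum the terms $\pm2j(t_j-t_j')$ cancel, and we get \eqref{two} at these points. The two sets have exterior balls of a fixed radius there, and they are closed in space-time. By \eqref{ext} and Fatou's lemma the inequality passes to the limit.
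\end{proof}

\begin{lemma}\label{density}
If $A$ is a subflow and $(x,t)\in A$, then $|A\cap Q_r(x,t)|\ge cr^{n+1+s}$.
\end{lemma}

\begin{proof}
We first find $\eps=\eps(n,s)>0$ such that
\begin{equation}\label{grow}
A_0\cap B_1=\emptyset\quad\text{and}\quad |A\cap(B_4\times(0,1))|<\eps\qquad\Longrightarrow\qquad A_1\cap B_2=\emptyset .
\end{equation}
The function $t\mapsto|A_t\cap\overline B_4|$ is upper semicontinuous, so it has a smooth majorant $m$ with $\int_0^1m<\eps$. If $\rho\in[1/2,3]$, $A_t\cap B_\rho=\emptyset$ and $x\in A_t\cap\partial B_\rho$, then \eqref{ext} gives
\[
H_s(x,A_t)\ge-2^sk+2\int_{B_1(x)\setminus B_\rho}\min\{K(z-x),N\}\,dz-2Nm(t)\ge3-2Nm(t)
\]
for a large $N=N(n,s)$. Take $\eps:=1/(8N)$ and $\rho(t):=\frac34+2t-2N\int_0^tm$. By (F2) and (F1), $A_t$ cannot meet $\overline B_{\rho(t)}$ for a first time. Since $\rho(1)>2$, this proves \eqref{grow}.

Now let $r=1$, $(x,t)=(0,0)$ and $\vartheta:=1/(2^{1+s}-1)$. Suppose that $|A\cap Q_1(0,0)|$ is small. By the weak $L^1$ bound for the parabolic maximal function, there is $(y,\tau)\notin A$ with $|y|<1/8$, $\tau=-\vartheta\rho_0^{1+s}$, $\rho_0\in(1/8,1/4)$, and
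\[
\big|A\cap Q_1(0,0)\cap\big(B_{4\rho}(y)\times(\tau,\tau+2\rho^{1+s})\big)\big|<\eps\rho^{n+1+s}\qquad\text{for all }\rho>0.
\]
For $\rho=2^{-j}\rho_0$ with $j$ large, $B_\rho(y)$ misses $A_{\tau+\vartheta\rho^{1+s}}$, because $A$ is closed. By \eqref{grow} and scaling, this property passes from $\rho$ to $2\rho$ as long as $2\rho\le\rho_0$. Thus $B_{\rho_0}(y)$ misses $A_0$, which contradicts $0\in A_0$.
\end{proof}

Next we show that a gap in space can be traded for a shift in time which is proportional to the gap.

\begin{proposition}\label{shift}
There is $c_1=c_1(n,s)\in(0,1)$ with the following property. Let $A,D$ be subflows, $O$ a bounded open set and $\varrho\in(0,+\infty]$. Assume that $A_t\cap\partial O=\emptyset$ and $\dist(A_t\cap O,A_t\setminus O)\ge\varrho$ for $t\in[0,\tau]$. If
\[
\dist(A_0\cap O,D_0)\ge\omega>0,\qquad 0\le\eps<s/4,\qquad \eps\tau^{1/(1+s)}+\tau\varrho^{-s}\le c_1\omega,
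\]
then $\dist(A_\tau\cap O,D_{(1-\eps)\tau})\ge\omega/2$.
\end{proposition}

\begin{proof}
Otherwise Lemma \ref{contact} applies with $\alpha=1-\eps$ and $w=\omega(\frac34-\frac t{4\tau})$. The sets $E:=(A_{\bar t}\cap O)-x$ and $F:=D_{\alpha\bar t}-y$ satisfy the assumptions of Lemma \ref{static} with $d=w(\bar t)$ and any $R>d$. From \eqref{two} and \eqref{sum} we get
\[
-\frac\omega{4\tau}\ge2(1-\eps)\mu(G)-2\eps\mu(E\triangle\Pi)-C\varrho^{-s}\ge-C\eps^{1+s}\omega^{-s}-C\varrho^{-s}\ge-Cc_1\frac\omega\tau,
\]
where for $\eps>0$ we chose $R=sd/(4\eps)$. This is impossible if $c_1$ is small.
\end{proof}

The last result of this section is a weak Harnack inequality.

\begin{proposition}\label{harnack}
Let $A,D$ be subflows, $(x_0,t_0)\in A$ and $0<r\le R$. Assume that $\dist(a,D_t)\ge r^{1+s}R^{-s}$ for all $t\in[t_0-r^{1+s},t_0]$ and $a\in A_t\cap\overline B_R(x_0)$. Then
\[
\dist(x_0,D_{t_0})\ge c\,r^{-n-s}\,|Q_r(x_0,t_0)\setminus(A\cup D)| .
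\]
\end{proposition}

\begin{proof}
We may assume $r=1$ and $(x_0,t_0)=(0,1)$. The weight $\eta(x):=(1+|x|^2)^{-(n+s)/2}$ has comparable values at points at distance at most $2$, and it satisfies
\begin{equation}\label{eta}
|\nabla\eta|+|\nabla^2\eta|\le C\eta,\qquad\int_{|z|\ge1}\eta(x+z)K(z)\,dz\le C\eta(x).
\end{equation}
Let $m$ be smooth, with $0\le m(t)\le|B_1\setminus(A_t\cup D_t)|$. Let $\delta_0,c_0$ be small constants and $C_0$ a large one, with $c_0|B_1|\le\delta_0/2$. Define $\delta(t)\in(0,\delta_0]$ by
\[
\delta'=c_0m-C_0\delta,\qquad0<\delta(0)<\min\{R^{-s},\delta_0/2\}.
\]
We claim that $\dist(a,D_t)>w(a,t):=\delta(t)\eta(a)$ for all $t\in[0,1]$ and $a\in A_t\cap\overline B_R$. The claim gives $\dist(0,D_1)\ge c_0e^{-C_0}\int_0^1m$. The conclusion then follows, because $|B_1\setminus(A_t\cup D_t)|$ is lower semicontinuous in $t$.

The claim holds at $t=0$. It can fail only where $w\ge R^{-s}$, and there $|a|\le R/2$. If it fails, Lemma \ref{contact} with $O=B_R$ and $\alpha=1$ provides $\bar t,x,y,\nu$. We drop $\bar t$ from the notation and set
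\[
\hat A:=A\cap\overline B_R,\qquad\Phi(a):=a+w(a)\nu,\qquad E:=\Phi(\hat A)-y,\qquad F:=D-y .
\]
The map $\Phi$ is a diffeomorphism close to the identity. If $e=\Phi(a)-y\in E$, then $F$ misses $B_{d}(e-d\nu)$ for all $d\le w(a)$. Hence \eqref{sum} holds, and Lemma \ref{static} applies with $d=cw(x)$ and any radius $R_0\in(\delta_0,1/2]$. It gives
\begin{equation}\label{M}
M:=\mu(E\triangle\Pi)\le kR_0^{-s}+CR_0\,\mu(G)/w(x).
\end{equation}
Here $\mu(G)<\infty$, because the curvatures in \eqref{two} are finite and $\Phi$ is smooth.

We now compare $H_s(x,\hat A)$ with $H_s(0,E)$. Put $\Psi(z):=\Phi^{-1}(y+z)-x$ and
\[
J(z):=K(\Psi(z))\det\nabla\Psi(z),\qquad J_0(z):=K(\nabla\Psi(0)z)\det\nabla\Psi(0).
\]
Then $H_s(x,\hat A)={\rm p.v.}\int(1-2\chi_E)J$. Indeed, $\Psi^{-1}(B_\eps)$ is symmetric up to a set of volume $O(\eps^{n+1})$, which is negligible since $s<1$. The kernel $J_0$ is even, and $|J_0-K|\le Cw(x)K$. Moreover,
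\[
|J-J_0|\le Cw(x)|z|K\ \text{ in }B_1,\qquad|J-J_0|\le C\big(w(x)+w(x+z)\big)K\ \text{ outside }B_1 .
\]
So $\int|J-J_0|\le Cw(x)$ by \eqref{eta}, and
\[
|H_s(x,\hat A)-H_s(0,E)|\le\int|J-J_0|+2\int_{E\triangle\Pi}|J_0-K|\le Cw(x)(1+M).
\]
We also have $|H_s(x,A)-H_s(x,\hat A)|\le CR^{-s}\le Cw(x)$ and $|\nabla w(x)|\le Cw(x)$. Thus \eqref{two}, \eqref{sum} and \eqref{M}, with $R_0=R_0(n,s)$ small and $\delta_0<R_0$, yield
\[
\delta'\eta(x)\ge2\mu(G)-Cw(x)(1+M)\ge\mu(G)-C\delta\eta(x).
\]
Finally, $K\ge c\eta(x)$ on $B_1-y$, and $|\Phi(\hat A)\cap B_1|\le|A\cap B_1|+C\delta$. Hence $\mu(G)\ge c\eta(x)(m-C\delta)$, and $\delta'\ge cm-C\delta$ with constants independent of $c_0$ and $C_0$. This is a contradiction if $c_0\le c$ and $C_0>C$.
\end{proof}

\section{Stability of mean convexity}\label{sec:stab}

Throughout this section $A$ and $D$ are subflows with $|A\cap D|=0$, and
\[
d_h(a,t):=\dist(a,D_{t-h}).
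\]
We say that an inequality for $d_h$ holds \emph{on $U$ after $t_0$} if it holds at all $(a,t)\in A$ with $a\in U$ and $t\ge t_0$. When $A=\{u\ge\lambda\}$ and $D=\{u\le\lambda\}$, the bound $d_h\ge\kappa h$ implies $A_t+B_{\kappa h}\subset A_{t-h}$.

The next lemma turns a very small lower bound for $d_h$ into one proportional to $h$.

\begin{lemma}\label{key}
There are $\Gamma>1$ and $c_*\in(0,1)$, depending only on $n$ and $s$, with the following property. Let $(x,t)\in A$, $0<\rho\le r$, $0<h\le\sigma\le\rho^{1+s}$, $\kappa>0$ and $R\ge\Gamma r$. Assume that
\begin{itemize}
\item[(a)] either $\rho=r$, or every point of $B_{\Gamma r}(x)$ is within distance $\rho$ of $D_{t-h}$;
\item[(b)] $d_{h'}\ge\kappa h'$ in $A\cap Q_{\Gamma r}(x,t)$ for all $h'\in(\sigma-h,\sigma]$;
\item[(c)] $d_h\ge(\Gamma r)^{1+s}R^{-s}$ in $A\cap\big(\overline B_R(x)\times[t-(\Gamma r)^{1+s},t]\big)$.
\end{itemize}
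Then $d_h(x,t)\ge c_*h\min\{\kappa r/\rho,\,r^{-s}\}$.
\end{lemma}

\begin{proof}
We may assume $r=1$, $(x,t)=(0,0)$ and $d_h(0,0)\le1$. Let $b':=3b+3$, $\Gamma:=2b'$ and
\[
S:=\{(z,\tau)\in Q_\Gamma(0,0):\ z\notin A_\tau\cup D_{\tau-h}\}.
\]
By (c) and Proposition \ref{harnack}, it is enough to prove that $|S|\ge ch/(1+\rho/\kappa)$.

For almost every $(z,\tau)\in B_\Gamma\times(-4,0]$ and every integer $i\ge1$ with $\tau-ih>-4$, we have
\begin{equation}\label{chain}
z\notin A_\tau\cup D_{\tau-ih}\qquad\Longrightarrow\qquad(z,\tau-lh)\in S\ \text{ for some }0\le l<i .
\end{equation}
To see this, take the largest $l<i$ with $z\notin A_{\tau-lh}$ and use $|A\cap D|=0$.

By (F2) and Lemma \ref{density}, the set $A':=A\cap(B_{2b+1}\times(-3,-2])$ has measure at least $c$. Let $P$ be the union of the sets $D_{\tau'}$ with $\tau'\in(-2,-\rho^{1+s}]$. By (a), each $z\in B_{2b+1}$ is within distance $(2b+2)\rho$ of $D_{-h}$, and so within distance $(3b+2)\rho$ of $D_{-\rho^{1+s}}$. Lemma \ref{density} then gives $|P\cap B_{b'\rho}(z)|\ge c\rho^n$. By Fubini's theorem there is $\xi\in B_{b'\rho}$ such that
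\[
W:=\{(z,\tau)\in A':\ z+\xi\in P\}
\]
has measure at least $c$. We estimate $|W|$ from above by splitting $W$ in two parts.

Suppose first that $z+\xi\in A_\tau$. Choose $\tau'$ as above with $z+\xi\in D_{\tau'}$, and an integer $i$ with $\tau+ih-\tau'\in(\sigma-h,\sigma]$. Then $\tau+ih\le0$ and $1\le i\le3/h$. By (b) we have $z+\xi\notin A_{\tau+ih}$, while $z+\xi\notin D_\tau$ for almost every such point. So \eqref{chain} gives $(z+\xi,\tau+lh)\in S$ for some $1\le l\le3/h$. This part of $W$ has measure at most $3|S|/h$.

Suppose now that $z+\xi\notin A_\tau$. Let $ih$ be the multiple of $h$ in $(\sigma-h,\sigma]$. Write $\xi=N\zeta$, with $|\zeta|<\kappa ih$ and $N$ a positive integer, $N\le1+b'\rho/(\kappa ih)$. For some $1\le j\le N$ the point $z':=z+j\zeta$ satisfies $z'\notin A_\tau$ and $z'-\zeta\in A_\tau$. By (b) we have $z'\notin D_{\tau-ih}$, so $(z',\tau-lh)\in S$ for some $0\le l<i$, up to a null set. Since $ih\le1$, this part of $W$ has measure at most $Ni|S|\le(1+b'\rho/\kappa)|S|/h$.

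Adding the two bounds we obtain the required estimate for $|S|$.
\end{proof}

We can now lower the time step by any factor, at the cost of a single factor $c_*$ in the speed.

\begin{lemma}\label{stage}
Let $0<\theta\le\sigma/2$ and $0<\kappa\le\sigma^{-s/(1+s)}$. Set
\[
m:=\sigma(\kappa\theta)^{-1-s},\qquad R_*:=Cm\big(\sigma/(\kappa\theta)\big)^{1/s},
\]
with $C$ large. If $d_h\ge\kappa h$ on $U+B_{R_*}$ after $t_0$ for all $h\in[\sigma/2,\sigma]$, then $d_h\ge c_*\kappa h$ on $U$ after $t_0+Cm\sigma$ for all $h\in[\theta,\sigma]$.
\end{lemma}

\begin{proof}
Let $r:=\sigma^{1/(1+s)}$, $g:=c_*\kappa\theta/2$ and $h_i:=\max\{\sigma/2-i(g/b)^{1+s},\theta\}$. Define $R\ge\Gamma r$ by $(\Gamma r)^{1+s}R^{-s}=g$. We show by induction that
\[
d_h\ge c_*\kappa h\quad\text{on }U+B_{R_*-iR}\text{ after }t_0+i\Gamma^{1+s}\sigma,\qquad\text{for all }h\in[h_i,\sigma].
\]
This is true for $i=0$. If it holds for $i$ and $h\in[h_{i+1},h_i]$, then (F2) gives $d_h\ge d_{h_i}-g\ge g$ in the same region. So Lemma \ref{key} applies with $\rho=r$, its assumption (b) being the hypothesis of the present lemma, and it gives the assertion for $i+1$. Since $m\ge1$, we reach $h_i=\theta$ in at most $Cm$ steps.
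\end{proof}

\begin{proposition}\label{exact}
For all $\kappa,\tau>0$ there is $\sigma_0(\kappa,\tau)>0$ with the following property. If $\sigma\le\sigma_0$ and $d_h\ge\kappa h$ on $\R^n$ after $t_0$ for all $h\in[\sigma/2,\sigma]$, then $d_h\ge c_*\kappa h$ on $\R^n$ after $t_0+\tau$ for all $h\in(0,\sigma]$.
\end{proposition}

\begin{proof}
Since $s<1$, we can fix $p$ with $1<p<2/(1+s)$. Let $\sigma_i:=\sigma^{p^i}$ and $\kappa_i:=c_*^i\kappa$. For small $\sigma$ we apply Lemma \ref{stage} successively, with parameters $\sigma_i$, $\kappa_i$ and $\theta=\sigma_{i+1}/2$. The total waiting time is at most
\[
C\sum_{i\ge0}\sigma_i^{2-p(1+s)}\kappa_i^{-1-s},
\]
which tends to zero with $\sigma$. Hence, for every $h\in(0,\sigma]$, the function $d_h$ has a positive lower bound on $\R^n$ after $t_0+\tau/2$. For $h\le\sigma/2$ we conclude by Lemma \ref{key}, with the original $\sigma$ and $\kappa$, with $\rho=r=\sigma^{1/(1+s)}$, and with $R$ large.
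\end{proof}

\section{Generic extinction}\label{sec:gen}

From now on $u$ is the solution with datum $u_0\in C^2_c(\R^n)$. Given $\lambda\in\R$, we set
\[
A:=\{u\ge\lambda\},\qquad D:=\{u\le\lambda\},\qquad D^\delta:=\{u\le\lambda-\delta\},\qquad d^\delta_h(a,t):=\dist(a,D^\delta_{t-h}).
\]
Let $O$ be a bounded open set and $T>0$. We say that \emph{an isolated piece vanishes in $O$ at time $T$} if $A_T$ meets $O$ but not $\partial O$, and $A_t\cap O=\emptyset$ for $t>T$ close to $T$. For $\lambda\in(0,\max u_0)$, this happens in particular when $T$ is the extinction time and $O$ is a large ball. Replacing $O$ with a smaller neighborhood of $A_T\cap O$ does not change $A_t\cap O$ for $t$ near $T$.

\begin{lemma}\label{generic}
Almost every $\lambda$ has the following two properties. First, $|\{u=\lambda\}|=0$. Second, whenever an isolated piece vanishes in $O$ at time $T$, after shrinking $O$ there is $\Lambda>0$ such that
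\begin{equation}\label{gen}
O\subset D^\delta_{T+\Lambda\delta}\qquad\text{for all small }\delta\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The first property fails for at most countably many $\lambda$. For every finite union $O'$ of rational open balls and all rationals $0\le t_1<t_2$, the function
\[
f(\lambda):=\sup\Big(\{t_1\}\cup\big\{t\in[t_1,t_2]:\ \max_{\overline{O'}}u(\cdot,t)\ge\lambda\big\}\Big)
\]
is nonincreasing. At almost every $\lambda$ these countably many functions are all differentiable. Given a vanishing piece, choose $O'$ with $A_T\cap O\subset O'\Subset O$, and $t_1<T<t_2$ close to $T$. Then $f(\lambda)=T$, so $f(\lambda-\delta)<T+\Lambda\delta<t_2$ for some $\Lambda$ and all small $\delta>0$. This gives \eqref{gen} for $O'$, and the case $\delta=0$ follows by continuity.
\end{proof}

We call such levels \emph{generic}. The core of the argument is to show that they are coarsely monotone at all small scales.

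\begin{proposition}\label{coarse}
Let $\lambda$ be generic, and let an isolated piece vanish in $O$ at time $T$. There are $q\in(0,1/2)$ and $r_0,\gamma,\eps_1>0$ such that, for every $\eps\in(0,\eps_1]$, the property
\begin{equation}\label{P}
d_h\ge\gamma hr^{-s}\quad\text{on $U$ after }T-r^{1+s},\qquad\text{for all }h\in[\eps r^{1+s}/2,\eps r^{1+s}],
\end{equation}
holds up to time $T$ with $U=O$ and $r=r_i:=q^ir_0$, for all sufficiently large $i$.
\end{proposition}

\begin{proof}
We restrict $A$ to times $t\le T$, assume \eqref{gen}, and denote \eqref{P} by $\mathcal P(U,r)$. Let $Z:=A_T\cap O$. Fix $0<r_0\le\varrho$ such that $2r_0^{1+s}<T$ and $\dist(A_t,\partial O)>\varrho$ for $t\in[T-2r_0^{1+s},T]$. By \eqref{gen} and (F2),
\begin{equation}\label{thin}
\dist(z,D^\delta_t)\le b(T+\Lambda\delta-t)^{1/(1+s)}\qquad\text{for }z\in O,\ t\le T\text{ and small }\delta\ge0 .
\end{equation}
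We define $q$ by $c_*^2q^{s-1}=64b\Gamma$, and we set
\[
\gamma:=\min\Big\{\frac{c_*q^s}8,\frac{r_0^s}2\Big\},\qquad\beta:=\min\Big\{c_1\gamma,\frac s8\Big\},\qquad\eps_0:=\min\Big\{1,\frac1{2L\Lambda}\Big\}.
\]
The proof has four steps. The first one passes from a scale to the next. The second gives \eqref{P} with $D^\delta$ in place of $D$, and the third removes $\delta$ near $Z$. The last one extends the estimate to the whole piece, whose diameter may be much larger than $r$.

\medskip

\noindent{\it Step 1.} Let $r\le r_0$, $R\ge r$, $0<\gamma'\le2\gamma$ and $0<h\le\sigma\le(qr)^{1+s}$. Let $\delta\ge0$ be small, with $\Lambda\delta\le(qr)^{1+s}$. Let $(x,t)\in A$ with $x\in O$ and $t\ge T-2(qr)^{1+s}$. Suppose that, after $T-r^{1+s}/2$,
\begin{equation}\label{hyp}
d^\delta_{h'}\ge c_*\gamma'h'r^{-s}\ \text{ on }B_r(x)\text{ for }h'\in(\sigma-h,\sigma],\qquad d_h^\delta\ge r^{1+s}R^{-s}\ \text{ on }\overline B_R(x).
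\end{equation}
We apply Lemma \ref{key} to $A$ and $D^\delta$, with $r/(4\Gamma)$ in place of $r$ and with $\rho=4bqr$. Assumption (a) follows from \eqref{thin}. We obtain
\begin{equation}\label{amp}
d^\delta_h(x,t)\ge c_*hr^{-s}\min\Big\{\frac{c_*\gamma'}{16b\Gamma q},1\Big\}\ge4\gamma'h(qr)^{-s}.
\end{equation}

\medskip

\noindent{\it Step 2.} Fix an integer $J\ge1$, and let $j>J$ be large. Set
\[
h_i:=\eps_0(1+\beta)^{-\min\{j-i,J\}}r_j^{1+s}\quad(0\le i\le j),\qquad\delta:=2Lh_0 .
\]
Then $h_i\le r_j^{1+s}$ and $\Lambda\delta\le(1+\beta)^{-J}r_j^{1+s}$. For $i\ge j-J$ the ratio $h_0/r_i^{1+s}$ has a positive lower bound independent of $j$. So for large $j$ we have
\begin{equation}\label{far}
r_i^{1+s}\varrho^{-s}\le c_1\gamma h_0r_i^{-s}\qquad\text{for }j-J\le i\le j .
\end{equation}
We claim that, for $0\le i\le j$,
\begin{equation}\label{ind}
d^\delta_h\ge2\gamma hr_i^{-s}\quad\text{on $O$ after }T-r_i^{1+s},\qquad\text{for all }h\in(0,h_i].
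\end{equation}
By \eqref{lip} and the choice of $\delta$,
\begin{equation}\label{base}
d_h^\delta\ge h_0\quad\text{on }\R^n,\qquad\text{for all }h\in[0,h_0].
\end{equation}
This gives \eqref{ind} for $i=0$.

Assume \eqref{ind} for some $i<j$, and let $h\le h_i$. Then \eqref{hyp} holds with $r=r_i$, $\sigma=h$ and $\gamma'=2\gamma$. Indeed, if $h\le h_0$ we use \eqref{base} and take $R$ large. If $h>h_0$, then $i>j-J$, and we use \eqref{ind} and \eqref{far} with $R=\varrho$. Writing $\tau:=r_{i+1}^{1+s}$, we deduce from \eqref{amp} that
\[
d_h^\delta\ge8\gamma hr_{i+1}^{-s}\quad\text{on $O$ after }T-2\tau,\qquad\text{for all }h\in(0,h_i].
\]

It remains to treat $h\in(h_i,h_{i+1}]$, in which case $i\ge j-J$. For $t\in[T-\tau,T]$ we apply Proposition \ref{shift} to $A$ started at time $t-\tau$ and to $D^\delta$ started at time $t-\tau-h_i$. We take $\omega=8\gamma h_ir_{i+1}^{-s}$, and $(h-h_i)/\tau\le\beta$ as the parameter $\eps$ of that proposition. Its hypothesis holds because, by \eqref{far},
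\[
\frac{h-h_i}\tau\,\tau^{1/(1+s)}+\tau\varrho^{-s}\le(\beta+c_1\gamma)h_ir_{i+1}^{-s}\le c_1\omega .
\]
We get $\dist(A_t\cap O,D^\delta_{t-h})\ge\omega/2\ge2\gamma hr_{i+1}^{-s}$, and \eqref{ind} is proved.

\medskip

\noindent{\it Step 3.} Let $\eps\le\eps_0/2$ and $N\ge1$. We show that $\mathcal P(Z+B_{Nr_j},r_j)$ holds for all large $j$.

We use Step 2, with $J$ to be chosen, and write $r=r_j$. Let $x_0\in Z$ and $Q:=Q_{(N+2)r}(x_0,T)$. By \eqref{base} with $h=0$, Proposition \ref{harnack} applies to $A$ and $D^\delta$ in $Q$. Together with \eqref{thin} and $|\{u=\lambda\}|=0$, it gives
\begin{equation}\label{slab}
|Q\cap(D\setminus D^\delta)|\le C(Nr)^{n+s}\dist(x_0,D^\delta_T)\le CN^{n+s}(1+\beta)^{-J/(1+s)}r^{n+1+s}.
\end{equation}

Suppose that \eqref{P} fails at $(a,t)$, with $a\in B_{Nr}(x_0)\subset O$. Then there is $z\in D_{t-h}$ with $|z-a|<\gamma hr^{-s}$. Let $\ell:=\gamma\eps r/2$. Every point $(z',t-h')$ of $Q_\ell(z,t-h)$ belongs to $Q$, and it satisfies $h\le h'\le h_j$ and $|z'-a|<2\gamma hr^{-s}$. By \eqref{ind} such a point is not in $D^\delta$. Lemma \ref{density}, applied to $D$, then gives
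\[
|Q\cap(D\setminus D^\delta)|\ge c(\gamma\eps r)^{n+1+s}.
\]
This contradicts \eqref{slab} if $J$ is large, depending on $\eps$, $N$ and $\gamma$ but not on $j$ or $x_0$.

\medskip

\noindent{\it Step 4.} We claim that there is $\eps_1\le\eps_0/2$ such that, for each $\eps\le\eps_1$ and some $N_0=N_0(\eps,\gamma)$,
\begin{equation}\label{prop}
\mathcal P(U+B_{N_0r},r)\ \Longrightarrow\ \mathcal P(U,qr)\qquad\text{for all }U\subset O,\ r\le r_0 .
\end{equation}
We use Lemma \ref{stage} with $\sigma=\eps r^{1+s}$, $\theta=\eps(qr)^{1+s}/2$ and $\kappa=\gamma r^{-s}$. The waiting time is $C\gamma^{-1-s}\eps^{1-s}r^{1+s}$, which is less than $r^{1+s}/2$ if $\eps_1$ is small. Define $R\ge r$ by $r^{1+s}R^{-s}=c_*\kappa\theta$. Both $R$ and $R_*$ are fixed multiples of $r$. So, if $N_0$ is large,
\[
d_h\ge c_*\gamma hr^{-s}\quad\text{on }U+B_{2R}\text{ after }T-r^{1+s}/2,\qquad\text{for all }h\in[\theta,\eps r^{1+s}].
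\]
For $h\in[\theta,2\theta]$ and $x\in U$ this implies \eqref{hyp}, with $\delta=0$, $\gamma'=\gamma$ and $2h$ in place of $\sigma$. Now \eqref{amp} gives \eqref{prop}.

Take $N=2N_0+1$ in Step 3, and fix $j$ large. By \eqref{prop} and induction, $\mathcal P(Z+B_{r_j+2N_0r_i},r_i)$ holds for all $i\ge j$. Since $A$ is closed, $A_t\cap O\subset Z+B_{r_j}$ for $t$ close to $T$. Hence $\mathcal P(O,r_i)$ holds for all large $i$.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
Let $n\ge2$, $s\in(0,1)$ and $u_0\in C^2_c(\R^n)$. For almost every $\lambda\in(0,\max u_0)$ the flow of $\{u_0\ge\lambda\}$ is eventually mean convex. Moreover, for almost every such $\lambda$ there is $\delta>0$ such that the same is true for every compact set $E$ with
\[
\{u_0\ge\lambda+\delta\}\subset E\subset\{u_0\ge\lambda-\delta\}.
\]
\end{theorem}

\begin{proof}
Let $\lambda$ be generic, $T$ the extinction time, and $O$ a ball containing all the sets $A_t$. We use Proposition \ref{coarse} with $\eps\le\sigma_0(\gamma,1/2)$, and then Proposition \ref{exact} at scale $r_i$. We find $t_*<T$ and $\kappa,\sigma_1>0$ such that $d_h\ge\kappa h$ on $\R^n$ after $t_*$, for all $h\le\sigma_1$. In other words,
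\begin{equation}\label{nest}
A_t+B_{\kappa h}\subset\{u(\cdot,t-h)>\lambda\}\qquad\text{for }t\ge t_*,\ 0<h\le\sigma_1 .
\end{equation}
Iterating this inclusion we get \eqref{emc}.

For the second assertion, let $\tau:=(T-t_*)/2$ and $\sigma:=\min\{\sigma_1,\sigma_0(\kappa/4,\tau)\}$. By \eqref{nest} and compactness, for small $\delta$ we have
\[
\dist\big(\{u(\cdot,t_*)\ge\lambda-2\delta\},\{u(\cdot,t_*-h)\le\lambda+\delta\}\big)\ge\kappa h/2\qquad\text{for all }h\in[\sigma/2,\sigma],
\]
and $\{u(\cdot,t)\ge\lambda+\delta\}\ne\emptyset$ for some $t>t_*+\tau$.

Let $v$ be the solution with datum $-\min\{\dist(\cdot,E),1\}$. Let $\lambda'<0$ be close to $0$, with $|\{v=\lambda'\}|=0$. By comparison,
\[
\{u\ge\lambda+\delta\}\subset\{v\ge0\}\subset\{v\ge\lambda'\}\subset\{u\ge\lambda-2\delta\}.
\]
By Proposition \ref{shift} with $\eps=0$ and $\varrho=+\infty$, the subflows $\{v\ge\lambda'\}$ and $\{v\le\lambda'\}$ satisfy $d_h\ge\kappa h/4$ on $\R^n$ after $t_*$, for $h\in[\sigma/2,\sigma]$. By Proposition \ref{exact}, the sets $\{v(\cdot,t)\ge\lambda'\}$ satisfy \eqref{emc} for $t\ge t_*+\tau$, with constant $c_*\kappa/4$. Letting $\lambda'\uparrow0$ we obtain the same for $E_t=\{v(\cdot,t)\ge0\}$, whose extinction time is larger than $t_*+\tau$.
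\end{proof}

\begin{corollary}\label{dense}
Let $2\le l\le\infty$. Among the closures of nonempty bounded open sets of class $C^l$, those whose flow is eventually mean convex contain an open and dense subset for the $C^l$ topology.
\end{corollary}

\begin{proof}
Write such a set as $\{u_0\ge1\}$, where $u_0\in C^l_c(\R^n)$ and $1$ is a regular value. Apply Theorem \ref{main} with $\lambda$ close to $1$.
\end{proof}

For the pieces which disappear before the extinction time, we obtain mean convexity at the scale of the singularity. Applied to $-u$, the same statement describes the closing of holes.

\begin{theorem}\label{pieces}
Let $\lambda$ be generic, and let an isolated piece vanish in $O$ at time $T$. There is $\kappa>0$ such that, for every $\eps>0$ and all $t<T$ sufficiently close to $T$,
\[
(A_{t+h}\cap O)+B_{\kappa h(T-t)^{-s/(1+s)}}\subset A_t\qquad\text{whenever }\eps(T-t)\le h\le T-t .
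\]
\end{theorem}

\begin{proof}
Choose $i$ with $r_{i+1}^{1+s}<T-t\le r_i^{1+s}$, and let $\eps':=\min\{\eps_1,\eps q^{1+s}\}$. Divide $[t,t+h]$ into equal intervals of length between $\eps'r_i^{1+s}/2$ and $\eps'r_i^{1+s}$. Applying Proposition \ref{coarse} to each of them, we get the inclusion with $\kappa=\gamma q^s$.
\end{proof}

Let $\Sigma$ be a nonempty closed set with $C^{1,1}$ boundary which solves \eqref{shr}. We call $\Sigma$ a \emph{blow-up} at $(x_0,T)$ if, along a sequence $r\to0$, the sets $r^{-1}(A_{T+r^{1+s}t}-x_0)$ converge to $|t|^{1/(1+s)}\Sigma$ in the Kuratowski sense for every $t<0$. We call it \emph{the tangent flow} if the convergence holds as $r\to0$.

\begin{corollary}\label{shrinkers}
Let $\lambda\in(0,\max u_0)$ be generic. Assume that either
\begin{itemize}
\item[(i)] $\Sigma$ is a blow-up at the extinction time, or
\item[(ii)] $\Sigma$ is compact and is the tangent flow at some point $(x_0,T)$ with $T>0$.
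\end{itemize}
Then $x\cdot\nu$ and $H_s(x,\Sigma)$ have a positive lower bound on $\partial\Sigma$.
\end{corollary}

\begin{proof}
We first check that in case (ii) an isolated piece vanishes at $x_0$. Let $\Sigma\subset B_N$. For small $r$, the convergence and (F2) show that $A_t$ misses $\partial B_{(N+3b)r}(x_0)$ when $|t-T|\le r^{1+s}$. So there is a ball $O$ centered at $x_0$ with $A_T\cap\overline O=\{x_0\}$, and $A_t\cap\partial O=\emptyset$ on some interval $[T,T+\tau]$.

During this interval $A_t\cap O$ cannot reach $\partial B_\eps(x_0)$ if $\eps$ is small. Indeed, at the first contact the curvature would be at least $k\eps^{-s}-C(O)>0$, against (F1). Thus $A_t\cap O\subset\{x_0\}$, and Lemma \ref{density} shows that $A_t\cap O=\emptyset$ for $t\in(T,T+\tau]$.

In both cases we may therefore pass to the limit in Theorem \ref{pieces}, and we get
\[
\vartheta\Sigma+B_{\kappa(1-\vartheta^{1+s})}\subset\Sigma\qquad\text{for all }\vartheta\in(0,1).
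\]
Letting $\vartheta\uparrow1$ at a point of $\partial\Sigma$ we find $x\cdot\nu\ge(1+s)\kappa$. By \eqref{shr}, this means $H_s(x,\Sigma)\ge\kappa$.
\end{proof}

\begin{remark}
Each radial self-shrinker of \cite{CN1} other than the ball has a boundary sphere on which $x\cdot\nu<0$. Hence it is never the tangent flow of a generic solution. Neither it nor a cylinder over it can be a blow-up at a generic extinction time.
\end{remark}

\begin{remark}
Our results say nothing about neckpinches before the extinction time, since \eqref{gen} is not available there. We also leave open whether Theorem \ref{pieces} holds with $\eps=0$, and whether every self-shrinker with $H_s>0$ is convex. By \cite{CN3}, a compact one need not be a ball.
\end{remark}

\end{document}
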